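\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Corollary}[Theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[Theorem]{Remark}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\curl}{curl}
\newcommand{\R}{\mathbb R}
\newcommand{\e}{\varepsilon}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cH}{\mathcal H}
\newcommand{\cM}{\mathcal M}
\newcommand{\cP}{\mathcal P}
\newcommand{\ddt}{\frac{\rm d}{{\rm d}t}}
\allowdisplaybreaks

\title[Global existence and low Mach number limit]
{Global existence and low Mach number limit for the full Navier--Stokes equations with large temperature variations}
\author{Claude}
\date{Autonomous unpublished manuscript}

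\begin{document}

\begin{abstract}
We study the low Mach number limit of the full compressible Navier--Stokes equations in $\R^3$, with temperature--dependent transport coefficients, large temperature variations and large ill--prepared data. Alazard (Arch Rational Mech Anal 180:1--73, 2006) justified this limit on a short time interval. The global--in--time results in the literature for temperature variations of order one concern well--prepared data near a weak diffusion wave. We prove three statements, with no smallness assumption on the data. First, for small Mach number the solution exists on any compact subinterval of the lifespan of the limit solution and converges to it. Second, the solutions are global and uniformly bounded for small Mach number if and only if the limit solution is global, and then they converge on the whole time half--line. Finally, the convergence is global in space, and no weighted decay of the initial temperature is needed. As an application, we obtain global classical solutions that start near a radial temperature profile of any size and carry sound waves of any size.
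\end{abstract}

\maketitle

\section{Introduction}

\subsection{Background and motivation}
A gas flow that is slow compared with sound need not be nearly isothermal. In a flame, or around a hot spot, the pressure is almost uniform while the temperature and the density change by a factor of order one. For a viscous and heat--conducting perfect gas in $\R^3$, the governing equations are
\begin{equation}\label{NSF}
\left\{\begin{aligned}
&\partial_t\rho+\dv(\rho u)=0,\\
&\rho D_tu+\e^{-2}\nabla P=\dv\mathbb S,\\
&\tfrac1{\gamma-1}\rho D_tT+P\dv u=\dv(\kappa(T)\nabla T)+\e^2\,\mathbb S:\nabla u .
\end{aligned}\right.
\end{equation}
Here $\rho$, $u$, $T$ and $P=\rho T$ are the density, velocity, temperature and pressure, and $(\rho,u,T)\to(1,0,1)$ as $|x|\to\infty$. Moreover, $D_t=\partial_t+u\cdot\nabla$, $\gamma>1$, $\e\in(0,1]$ is the Mach number, and
\[
\mathbb S=\mathbb S(u,T)=\mu(T)(\nabla u+\nabla^tu)+\lambda(T)\dv u\,{\rm Id}.
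\]
The functions $\mu,\lambda,\kappa\in C^\infty(0,\infty)$ are fixed and satisfy $\mu>0$, $2\mu+3\lambda\ge0$, $\kappa>0$. We put $\nu=2\mu+\lambda>0$ and $k=\frac{\gamma-1}{\gamma}\kappa$.

If $P-1=O(\e)$ and $T-1=O(1)$, the formal limit of \eqref{NSF} as $\e\to0$ is the zero Mach number system (see \cite{Lions,Majda})
\begin{equation}\label{LIM}
\left\{\begin{aligned}
&\bar u=\bar v+k(\bar T)\nabla\bar T,\qquad \dv\bar v=0,\\
&\bar T^{-1}(\partial_t\bar u+\bar u\cdot\nabla\bar u)+\nabla\pi=\dv\mathbb S(\bar u,\bar T),\\
&\partial_t\bar T+\bar u\cdot\nabla\bar T=\bar T\dv\bar u .
\end{aligned}\right.
\end{equation}
For $\bar T\equiv1$ this is the incompressible Navier--Stokes system. The justification of \eqref{LIM} meets several obstacles:
\begin{itemize}
\item The sound speed depends on the unknown $T$, so differentiating the equations produces terms of size $1/\e$.
\item Heat conduction enters the singular part of the system and destroys its skew--symmetry.
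\item Ill--prepared data carry sound waves that do not tend to zero in any $H^s$. They travel through a medium that is itself unknown.
\end{itemize}

For isentropic flows the first two obstacles are absent, and the theory is well developed \cite{KM,DG,Danchin,Fujii}. In particular, Danchin \cite{Danchin} and Fujii \cite{Fujii} proved that the compressible solution with large ill--prepared data is global for small $\e$ whenever the incompressible solution is global in a critical space. M\'etivier--Schochet \cite{MS} treated the non--isentropic Euler equations on a short time interval. For \eqref{NSF}, Alazard \cite{Alazard} obtained uniform bounds on a time interval that depends on the size of the data. He also proved convergence, locally in space, when the initial temperature perturbation lies in a weighted Sobolev space. For bounded domains we refer to Gu--Jiang--Ju--Ou \cite{GJJO}, and for \eqref{LIM} itself to \cite{DL,Liao,BGZ}.

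Much less is known for large times. Huang--Wang--Wang \cite{HWW} proved global--in--time convergence to a diffusion wave in one dimension. Recently, Ju--Li--Meng \cite{JLM} obtained the first result of this kind in three dimensions, near a planar diffusion wave on $\R\times\mathbb T^2$. Their global theorem requires well--prepared data and a small temperature difference between the far fields. For ill--prepared data their result is local in time.

This leaves a basic question: does the large--data theorem of Danchin and Fujii hold for the full system with large temperature variations? The purpose of this paper is to show that it does.

\subsection{New formulation of system \eqref{NSF} and main results}
We introduce
\[
P=e^{\e p},\qquad g=k(T)\nabla T,\qquad w=u-g,\qquad V=(w,g),\qquad Z=(p,w,g).
\]
Then \eqref{NSF} is equivalent to
\begin{equation}\label{NEW}
\left\{\begin{aligned}
&D_tp+\frac\gamma\e\dv w=f,\\
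&D_tu+\frac T\e\nabla p=Te^{-\e p}\dv\mathbb S,\\
&D_tT=T(h+\e f),
\end{aligned}\right.
\end{equation}
where
\[
h=\dv g-(\gamma-1)\dv w,\qquad
f=\gamma\frac{e^{-\e p}-1}{\e}\dv g+(\gamma-1)\e e^{-\e p}\,\mathbb S:\nabla u .
\]
The energy and the dissipation are
\[
\cE=\|Z\|_{H^4}^2,\qquad \cD=\|\nabla p\|_{H^3}^2+\|\nabla V\|_{H^4}^2 .
\]

We write $\|\cdot\|$ and $\langle\cdot,\cdot\rangle$ for the norm and the pairing of $L^2(\R^3)$, and $\mathbb Q=\nabla\Delta^{-1}\dv$. We denote by $\mathbb P_T$ the projection onto divergence--free fields that is orthogonal in $L^2(T^{-1}{\rm d}x)$. Thus $w-\mathbb P_Tw$ has the form $T\nabla\phi$, and $\mathbb P_Tu=\mathbb P_Tw$ because $g/T$ is a gradient.

A solution of \eqref{NEW} on an interval $I$ will always satisfy $T>0$ and
\begin{equation}\label{class}
p\in C(I;H^4),\qquad u\in C(I;H^4)\cap L^2_{loc}(I;H^5),\qquad T-1\in C(I;H^5)\cap L^2_{loc}(I;H^6).
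\end{equation}
Solutions $(\bar u,\bar T)$ of \eqref{LIM} are taken in the same class, with $\nabla\pi\in L^2_{loc}(I;L^2)$. We put $\bar V=(\bar v,k(\bar T)\nabla\bar T)$. Both systems are locally well--posed; see Lemma \ref{local} and Proposition \ref{limloc}.

Let $\e$ range over $(0,1]$, or over a sequence tending to zero. We consider initial data such that $T_0^\e>0$,
\begin{equation}\label{data1}
\|(p_0^\e,u_0^\e)\|_{H^4}+\|T_0^\e-1\|_{H^5}+\|1/T_0^\e\|_{L^\infty}\le M_0,
\end{equation}
and
\begin{equation}\label{data2}
\|T_0^\e-\bar T_0\|+\|\mathbb P_{T_0^\e}u_0^\e-\bar v_0\|\to0\qquad\text{as }\e\to0 .
\end{equation}
The constant $M_0$ is arbitrary, and the acoustic part of the data need not converge.

\begin{Theorem}\label{main}
Assume \eqref{data1}--\eqref{data2}. Let $(\bar u,\bar T)$ be the maximal solution of \eqref{LIM} with $(\bar v,\bar T)|_{t=0}=(\bar v_0,\bar T_0)$, and let $\tau^*\in(0,\infty]$ be its lifespan. Let $(p^\e,u^\e,T^\e)$ be the maximal solution of \eqref{NEW}, and set $v^\e=\mathbb P_{T^\e}u^\e$.
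\begin{itemize}
\item {\bf Lifespan.} Let $\tau<\tau^*$. For small $\e$, the solution $(p^\e,u^\e,T^\e)$ exists on $[0,\tau]$, and $\sup_{[0,\tau]}\cE+\int_0^\tau\cD\,{\rm d}t$ is bounded independently of $\e$. For every $s<4$,
\begin{equation}\label{conv1}
\sup_{[0,\tau]}\big(\|T^\e-\bar T\|_{H^{s+1}}+\|v^\e-\bar v\|_{H^s}\big)
+\|(p^\e,u^\e-\bar u)\|_{L^2(0,\tau;W^{2,\infty})}\to0 .
\end{equation}
\item {\bf Global existence.} If $\tau^*=\infty$, there are $\e_0,C>0$ such that for $\e\le\e_0$ the solution is global and
\begin{equation}\label{unif}
C^{-1}\le T^\e\le C,\qquad \sup_{t\ge0}\cE(t)+\int_0^\infty\cD\,{\rm d}t\le C .
\end{equation}
Moreover, $\|(p^\e,u^\e,T^\e-1)(t)\|_{W^{2,\infty}}\to0$ as $t\to\infty$, uniformly in $\e\le\e_0$. As $\e\to0$,
\begin{equation}\label{conv2}
\sup_{t\ge0}\big(\|T^\e-\bar T\|_{W^{3,\infty}}+\|v^\e-\bar v\|_{W^{2,\infty}}\big)
+\|(p^\e,u^\e-\bar u)\|_{L^2(0,\infty;W^{2,\infty})}\to0 .
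\end{equation}
\item {\bf Converse.} If the solutions are global and satisfy \eqref{unif} along some sequence $\e\to0$, then $\tau^*=\infty$.
\end{itemize}
\end{Theorem}

\begin{Corollary}\label{cor}
Let $\bar v_0\in H^4$ be divergence free, $\bar T_0-1\in H^5$ and $\bar T_0>0$. Suppose that the corresponding solution of \eqref{LIM} is global. Then for every $M_0$ there are $\eta,\e_0>0$ such that, for $\e\le\e_0$, all data obeying \eqref{data1} and
\[
\|T_0^\e-\bar T_0\|+\|\mathbb P_{T_0^\e}u_0^\e-\bar v_0\|\le\eta
\]
generate a global solution of \eqref{NEW}. The hypothesis holds in each of the following cases:
\begin{itemize}
\item[(a)] $\bar T_0$ is radial, of any size, and $\bar v_0=0$;
\item[(b)] $\bar T_0\equiv1$, and $\bar v_0$ generates a global $H^4$ solution of the incompressible Navier--Stokes equations with viscosity $\mu(1)$;
\item[(c)] $\|W_0\|\,\|\nabla W_0\|\le c_0$, where $W_0=(\bar v_0,\nabla\log\bar T_0)$ and $c_0>0$ depends only on $\gamma,\mu,\lambda,\kappa$.
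\end{itemize}
\end{Corollary}

\begin{remark}
Theorem \ref{main} goes beyond \cite{Alazard} in three respects. The short time interval is replaced by the whole lifespan of the limit flow, including $[0,\infty)$. The convergence is global in space. The weighted decay assumption on the temperature is removed. In contrast with the global theorems of \cite{HWW,JLM}, the data are ill--prepared and large.

By the converse statement, the hypothesis $\tau^*=\infty$ is necessary for \eqref{unif}. We assume no decay or time integrability of the limit solution; these are proved. On the other hand, our bounds are not uniform in the Reynolds and P\'eclet numbers, as those of \cite{Alazard} are, and we obtain no rate in $\e$.
\end{remark}

We now explain the proof. Its starting point is an idea of Li--Wang--Wu--Zhang \cite{LWWZ} for a compressible two--fluid model. There each of the two fraction densities behaves badly. However, the combination of them that represents the pressure forms a closed dissipative family together with the velocities and the density gradients. The worst nonlinear terms are then written as derivatives plus harmless terms.

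At low Mach number, \eqref{NSF} has the same structure, with $\rho$ and $T$ in place of the fraction densities. We therefore build the energy on $Z$ and leave $\|T-1\|$ out of it. Every nonlinear term becomes a product of derivatives of $Z$, and all components of $Z$ scale like a velocity. The unknown $w$ already appears in \cite{Alazard,DL}. The proof has four steps.

First, we show that sound waves disperse in $L^\infty$ in any fixed medium $T\in1+H^5$. We combine the RAGE theorem, which Feireisl \cite{Feireisl} used for acoustic waves, with the Strichartz inequality. The acoustic operator is conjugate to a Schr\"odinger operator with potential in $L^2(\R^3)$. The exponent $2$ is exactly the one allowed by the theorem of Koch--Tataru \cite{KT} on embedded eigenvalues, and this is why no weights are needed.

Second, we prove the estimate
\[
\cE(t)+\int_0^t\cD\le C\cE(0)\exp\Big(C\int_0^t\big(\|Z\|_{W^{2,\infty}}+\|Z\|_{W^{2,\infty}}^6\big)^2\Big),
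\]
in which $C$ depends only on lower norms of the temperature. To do so we differentiate with an elliptic operator that commutes exactly with the singular operator. This merges the two separate estimates of \cite{MS}, for powers of the acoustic operator and for a weighted vorticity. Since sound waves disperse, the exponent is in the limit determined by the solution of \eqref{LIM} alone.

Third, we show that every global solution of \eqref{LIM} has finite total dissipation. This is an analogue of the theorem of Gallagher--Iftimie--Planchon \cite{GIP} for incompressible flows. It gives a bound for $\cE+\int\cD$ that does not depend on the length of the time interval.

In the last step, this bound provides a time at which $\nabla Z$ is very small. The sound waves may still be large in $L^2$ at that time, but a dilation makes the whole of $\cE$ small. The solution then continues forever.

\section{Spectral analysis and linear estimates}

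\subsection{Reformulation}
Throughout Sections 2 and 3, we consider a solution of \eqref{NEW} such that
\begin{equation}\label{KM}
K^{-1}\le T\le K,\qquad \|\nabla T\|_{H^3}\le K,\qquad \cE\le M^2 .
\end{equation}
Constants $c_K,C_K$ depend on $K$ but not on $M$. Constants $C_M$ depend on $K$ and $M$. None of them depends on $\e$ or on the time interval.

A \emph{monomial of weight $m$} is an expression
\[
c(T)\,\partial^{\alpha_1}Z_{i_1}\cdots\partial^{\alpha_r}Z_{i_r},\qquad r\ge2,\qquad \sum_{j=1}^r(|\alpha_j|+1)=m,
\]
with $c\in C^\infty(0,\infty)$ independent of $\e$. The symbol $\cP_m$ stands for any finite sum of such monomials, or an array of such sums. Since $\nabla T=g/k(T)$, a spatial derivative of a $\cP_m$ is a $\cP_{m+1}$.

Let $\Phi(T)=\int_1^Tk(s)\,{\rm d}s$, so that $g=\nabla\Phi(T)$. The third equation of \eqref{NEW} gives
\[
D_tg=kT\nabla h+\frac{(kT)'}{k}hg-\sum_jg_j\nabla u_j+\e\nabla(kTf).
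\]
We also have $\curl g=0$, and $\dv\mathbb S=-\mu\curl\curl w+\nu\nabla\dv u$ up to terms of the form $c(T)g_i\partial_ju_l$. Consequently,
\begin{equation}\label{Z}
D_tZ+\frac1\e\cA Z-T\cB Z=F+\e G .
\end{equation}
Here, for $X=(X_p,X_w,X_g)=(X_p,X_V)$,
\[
\cA X=\begin{pmatrix}\gamma\dv X_w\\ T\nabla X_p\\0\end{pmatrix},\quad
\cB X=\begin{pmatrix}0\\ -\mu\curl\curl X_w+(\nu+(\gamma-1)k)\nabla\dv X_w+(\nu-k)\nabla\dv X_g\\
-k\curl\curl X_g+k\nabla\dv X_g-(\gamma-1)k\nabla\dv X_w\end{pmatrix}.
\]
Further, $F_p=-\gamma p\dv g$, and $F_V$ is a sum of terms $c(T)g_i\partial_jV_l$. Thus $F$ is a $\cP_3$ and $|F|\le C_K|Z||\nabla V|$. Finally,
\begin{gather*}
G_p=\gamma\frac{e^{-\e p}-1+\e p}{\e^2}\dv g+(\gamma-1)e^{-\e p}\,\mathbb S:\nabla u,\\
G_g=\nabla(kTf),\qquad G_w=T\frac{e^{-\e p}-1}{\e}\dv\mathbb S-G_g .
\end{gather*}
Lemma \ref{calculus} gives
\begin{align}
\|f\|_{H^4}+\|G_p\|_{H^4}+\|G_V\|_{H^3}&\le C_M\|\nabla Z\|_{H^3}\|\nabla V\|_{H^4}\le C_M\min\{\cD^{1/2},\cD\},\label{G}\\
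\|f\|_{H^3}+\|G\|_{H^2}+\|\partial_tT\|_{H^3}&\le C_M .\label{G2}
\end{align}

\subsection{Structure of the linear operators}
Define
\[
b=\frac{(\gamma+1)\nu+(\gamma-1)k}{(\gamma-1)^2k},\qquad
\Sigma X=\Big(\frac{X_p}\gamma,\frac{X_w}T,\frac{bX_g}T\Big),\qquad
\cH(X)=\frac12\langle\Sigma X,X\rangle .
\]

\begin{Lemma}\label{basic}
Let $X\in C_tL^2$, with $X_V\in L^2_tH^1$, solve $D_tX+\e^{-1}\cA X-T\cB X=\mathcal R$, where $\mathcal R_p\in L^2_tL^2$ and $\mathcal R_V\in L^2_tH^{-1}$. Then
\begin{equation}\label{basicE}
\ddt\cH(X)+c_K\|\nabla X_V\|^2\le\langle\mathcal R,\Sigma X\rangle
+C_K\int\Big((|\nabla V|+\e|f|)|X|^2+|g||X_V||\nabla X_V|\Big){\rm d}x .
\end{equation}
\end{Lemma}

\begin{proof}
We have
\[
\ddt\cH(X)=\langle D_tX,\Sigma X\rangle+\frac12\langle(D_t\Sigma+\Sigma\dv u)X,X\rangle .
\]
For $X_p$ this is justified by Friedrichs' lemma, because $u$ is Lipschitz and $D_tX_p\in L^2_tL^2$. For $X_V$ it is the usual $H^1$--$H^{-1}$ identity. By \eqref{NEW}, $|D_t\Sigma|\le C_K(|\nabla V|+\e|f|)$. The singular term vanishes:
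\[
\langle\cA X,\Sigma X\rangle=\langle\dv X_w,X_p\rangle+\langle\nabla X_p,X_w\rangle=0 .
\]
Integrate by parts in $-\langle T\cB X,\Sigma X\rangle$. Derivatives that fall on the coefficients give the last term of \eqref{basicE}. With $y=\dv X_w$ and $z=\dv X_g$, the remaining integrand is
\[
\mu|\curl X_w|^2+bk|\curl X_g|^2+(\nu+(\gamma-1)k)\Big(y-\frac z{\gamma-1}\Big)^2+\frac{\gamma\nu}{(\gamma-1)^2}z^2 .
\]
Its integral is at least $c_K\|\nabla X_V\|^2$.
\end{proof}

To estimate derivatives, we use the operator
\[
\cM X=\Big(\dv(T\nabla X_p),\ \ T\nabla\dv X_w-\curl\big(T^2\curl(X_w/T)\big),\ \ T\Delta X_g\Big).
\]

\begin{Lemma}\label{comm}
We have $\cM\cA=\cA\cM$ and
\begin{equation}\label{ell}
\|\cM^2X-T^2\Delta^2X\|\le C_K\|\nabla X\|_{H^2}\qquad\text{for }X\in H^3 .
\end{equation}
The function $Y=\cM^2Z$ is of the form $T^2\Delta^2Z+\cP_5$ and solves
\begin{equation}\label{Y}
D_tY+\frac1\e\cA Y-T\cB Y=F'+\e G' .
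\end{equation}
Here $F'$ is a $\cP_7$ that contains no fifth derivative of $p$, and $\|G'_p\|+\|G'_V\|_{H^{-1}}\le C_M\cD^{1/2}$.
\end{Lemma}

\begin{proof}
Since $\dv\curl=0$ and $\curl\nabla=0$, both $\cM\cA X$ and $\cA\cM X$ equal
\[
\big(\gamma\dv(T\nabla\dv X_w),\ T\nabla\dv(T\nabla X_p),\ 0\big).
\]
Next, $T^2\curl(X_w/T)=T\curl X_w-\nabla T\times X_w$. So $\cM$ is linear in $T$, with principal part $T\Delta$. Hence $\cM^2X-T^2\Delta^2X$ is a linear combination, with constant coefficients, of terms
\[
\nabla^iT\,\nabla^jT\,\nabla^lX,\qquad i+j+l=4,\quad l\le3 .
\]
If $l\le1$, we bound $\nabla^iT\nabla^jT$ in $L^2$ and use $\|X\|_{W^{1,\infty}}\le C\|\nabla X\|_{H^2}$. If $l\ge2$, we bound $\nabla^iT\nabla^jT$ in $L^\infty$. This proves \eqref{ell} and the form of $Y$.

Applying $\cM^2$ to \eqref{Z}, we find that the right--hand side of \eqref{Y} is
\[
\cM^2(F+\e G)+[\partial_t,\cM^2]Z+[u\cdot\nabla,\cM^2]Z+[\cM^2,T\cB]Z .
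\]
The terms $\cM^2F$ and $[u\cdot\nabla,\cM^2]Z$ are $\cP_7$'s, with at most four derivatives on $p$. The last commutator does not involve $p$. It is a $\cP_7$, since both products equal $T^3\cB\Delta^2Z+\cP_7$.

The term $[\partial_t,\cM^2]Z$ is a combination of products $\nabla^i\partial_tT\,\nabla^jT\,\nabla^lZ$ with $i+j+l=4$, where
\[
\partial_tT=Th-u\cdot g/k+\e Tf .
\]
The first two parts of $\partial_tT$ give $\cP_7$'s, with at most four derivatives on $p$. The third gives a term bounded in $L^2$ by $\e C_M\|f\|_{H^4}$, which we put into $\e G'$ together with $\e\cM^2G$. The bound for $G'$ follows from \eqref{G} and \eqref{ell}.
\end{proof}

\subsection{Spectral analysis and decay of acoustic waves}
Let $T_*$ be independent of time, with $T_*-1\in H^5$ and $K^{-1}\le T_*\le K$. Consider
\begin{equation}\label{ac}
\partial_rq+\gamma\dv z=0,\qquad \partial_rz+T_*\nabla q=0,\qquad (q,z)|_{r=0}=U_0 .
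\end{equation}
The quantity $\int(q^2/\gamma+|z|^2/T_*)$ is conserved, and so is the same quantity for $\partial_r(q,z)$. Hence
\begin{equation}\label{acb}
\|(q,z)(r)\|\le C_K\|U_0\|,\qquad \|(q,\mathbb Qz)(r)\|_{H^1}\le C_K\|U_0\|_{H^1}.
\end{equation}
Let $|\cdot|_*$ be the norm of $L^2+L^4$, and define
\[
m_J(T_*)=\sup_{\|U_0\|_{H^2}\le1}\frac1J\int_0^J|(q,\mathbb Qz)(r)|_*\,{\rm d}r\le C_K .
\]
By Duhamel's formula and \eqref{acb}, $|m_J(T_1)-m_J(T_2)|\le C_KJ\|T_1-T_2\|_{L^\infty}$.

\begin{Proposition}\label{disp}
For each such $T_*$, we have $m_J(T_*)\to0$ as $J\to\infty$.
\end{Proposition}

\begin{proof}
\emph{Step 1. Absence of eigenvalues.} The operator $L=-\gamma\dv(T_*\nabla\,\cdot\,)$, with domain $H^2$, is self--adjoint, nonnegative and injective. Suppose that $L\phi=\gamma\omega\phi$ with $\omega>0$. Then $\psi=\sqrt{T_*}\,\phi\in H^2$ satisfies
\[
-\Delta\psi-\mathcal V\psi=\omega\psi,\qquad
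\mathcal V=\omega\Big(\frac1{T_*}-1\Big)-\frac{\Delta\sqrt{T_*}}{\sqrt{T_*}}\in L^2(\R^3).
\]
By Lemma \ref{spec}(i), $\psi=0$. So $L$ and $\sqrt L$ have no eigenvalues.

\emph{Step 2. Local decay.} Write $U_0=(q_0,z_0)$. Then $q(r)={\rm Re}\,(e^{ir\sqrt L}\varphi)$, where $\varphi=q_0+i\gamma L^{-1/2}\dv z_0$ and $\|(1+L)\varphi\|\le C\|U_0\|_{H^2}$. The operator $(T_*-1)\nabla(1+L)^{-1}$ is compact on $L^2$, because $T_*-1$ vanishes at infinity. Lemma \ref{spec}(ii) therefore gives
\[
\omega_J:=\sup_{\|U_0\|_{H^2}\le1}\frac1J\int_0^J\|(T_*-1)\nabla q(r)\|\,{\rm d}r\to0 .
\]

\emph{Step 3. Comparison with free waves.} Let $\|U_0\|_{H^2}\le1$ and $I=[r_0,r_0+\ell]$. Let $(q^0,z^0)$ solve \eqref{ac} with $T_*$ replaced by $1$, and agree with $(q,z)$ at $r=r_0$. The energy estimate gives
\[
\sup_I\|(q-q^0,z-z^0)\|\le C\int_I\|(T_*-1)\nabla q\|\,{\rm d}r .
\]
The pair $(q^0,\mathbb Qz^0)$ is a sum of two free half--waves. By Lemma \ref{spec}(iii) and \eqref{acb}, it is bounded in $L^4(\R\times\R^3)$ by $C_K$. Thus
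\[
\int_I|(q,\mathbb Qz)|_*\,{\rm d}r\le C_K\ell^{3/4}+C\ell\int_I\|(T_*-1)\nabla q\|\,{\rm d}r .
\]
We split $[0,J]$ into such intervals and one remainder of length less than $\ell$. This yields $m_J\le C_K(\ell^{-1/4}+\ell\omega_J+\ell/J)$. Let $J\to\infty$, and then $\ell\to\infty$.
\end{proof}

\section{Energy estimates for the nonlinear system}
We keep the assumption \eqref{KM}, and set
\[
N=\|Z\|_{W^{2,\infty}}+\|Z\|_{W^{2,\infty}}^6 .
\]
Since $\|Z\|_{W^{2,\infty}}\le C\|\nabla Z\|_{H^3}$, we have $N\le C_M\cD^{1/2}$.

A monomial of weight at most $7$ has at most one factor with more than two derivatives. We put the factor of highest order in $L^2$ and the others in $L^\infty$. This gives
\begin{equation}\label{mono}
\|\cP_m\|\le C_KN\cE^{1/2}\quad(m\le6),\qquad \|F'\|\le C_KN\big(\cE^{1/2}+\|\nabla^5V\|\big).
\end{equation}
From \eqref{ell} and interpolation we also get
\begin{equation}\label{equiv}
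\|Y\|\le C_K\min\{\cE^{1/2},\cD^{1/2}\},\qquad c_K\cE\le\cH(Z)+\cH(Y)\le C_K\cE .
\end{equation}
We first derive the dissipation of $V$.

\begin{Lemma}\label{L1}
Under \eqref{KM},
\begin{equation}\label{E1}
\ddt\big(\cH(Z)+\cH(Y)\big)+c_K\|\nabla V\|_{H^4}^2\le C_K\big(N^2\cE+N\cE^{1/2}\cD^{1/2}\big)+\e C_M\cD .
\end{equation}
\end{Lemma}

\begin{proof}
Apply Lemma \ref{basic} to \eqref{Z}. The terms without a factor $\e$ are bounded by
\[
C_K\int|Z|^2|\nabla V|\le C_KN\cE^{1/2}\cD^{1/2}.
\]
The others are bounded by $\e C_M\cD$, thanks to \eqref{G}.

Next, apply Lemma \ref{basic} to \eqref{Y}. By \eqref{mono} and \eqref{equiv},
\[
|\langle F',\Sigma Y\rangle|+\int|\nabla V||Y|^2\le C_KN\cE^{1/2}\cD^{1/2}.
\]
Moreover, $\int|g||Y_V||\nabla Y_V|\le C_KN\cE^{1/2}\|\nabla Y_V\|$, which we treat by Young's inequality. Since $\nabla Y_V=T^2\nabla\Delta^2V+\cP_6$, we have
\[
\|\nabla^5V\|^2\le C_K\big(\|\nabla Y_V\|^2+N^2\cE\big),\qquad \|Y_V\|_{H^1}\le C_M\cD^{1/2}.
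\]
The second bound, together with Lemma \ref{comm} and \eqref{G}, shows that the terms containing $G'$ or $f$ are at most $\e C_M\cD$. We add the two estimates and use $\|\nabla V\|_{H^4}\le C(\|\nabla V\|+\|\nabla^5V\|)$.
\end{proof}

The dissipation of $p$ comes from the classical cross term of \cite{MN}, with a weight $\e$.

\begin{Lemma}\label{L2}
Let $\mathcal I=\sum_{|\alpha|\le3}\langle\partial^\alpha w,\partial^\alpha\nabla p\rangle$. Under \eqref{KM},
\begin{equation}\label{E2}
\e\ddt\mathcal I+c_K\|\nabla p\|_{H^3}^2\le C\|\nabla V\|_{H^3}^2+C_KN^2\cE+\e C_M\cD .
\end{equation}
\end{Lemma}

\begin{proof}
By \eqref{Z} and \eqref{G}, the functions $\e\partial_tw+T\nabla p$ and $\e\partial_tp+\gamma\dv w$ are bounded in $H^3$ by $\e C_M\cD^{1/2}$. Hence
\[
\e\ddt\mathcal I+\sum_{|\alpha|\le3}\langle\partial^\alpha(T\nabla p),\partial^\alpha\nabla p\rangle
\le\gamma\sum_{|\alpha|\le3}\|\partial^\alpha\dv w\|^2+\e C_M\cD .
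\]
The commutator $[\partial^\alpha,T]\nabla p$ is a $\cP_{|\alpha|+2}$. So \eqref{E2} follows from \eqref{mono} and Young's inequality.
\end{proof}

\begin{Proposition}\label{tame}
There are $A_K\ge1$, depending only on $K$, and $\e_1(K,M)>0$ with the following property. If $\e\le\e_1$ and \eqref{KM} holds on $[0,t]$, then
\begin{equation}\label{tameE}
\sup_{[0,t]}\cE+\int_0^t\cD\le A_K\,\cE(0)\exp\Big(A_K\int_0^tN^2\Big).
\end{equation}
\end{Proposition}

\begin{proof}
Let $\mathcal L=\cH(Z)+\cH(Y)+\delta\e\mathcal I$, with $\delta=\delta(K)$ small. By \eqref{equiv}, $\mathcal L$ is equivalent to $\cE$, with constants depending only on $K$. We add $\delta$ times \eqref{E2} to \eqref{E1} and use Young's inequality to get
\[
\ddt\mathcal L+c_K\cD\le C_KN^2\mathcal L+\e C_M\cD .
\]
For $\e\le c_K/(2C_M)$ the last term is absorbed. Gronwall's inequality gives \eqref{tameE}.
\end{proof}

\begin{Lemma}\label{small}
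There are $\delta_0,\e_2,C>0$ such that any solution of \eqref{NEW} with $\e\le\e_2$ and $\cE(0)\le\delta_0^2$ is global, and satisfies \eqref{KM} with $K=2$, $M=1$, as well as
\[
\sup_{t\ge0}\big(\cE+\|T-1\|_{L^\infty}^2\big)+\int_0^\infty\cD\le C\cE(0).
\]
\end{Lemma}

\begin{proof}
We have $\|\Phi(T)\|_{L^\infty}\le C\|g\|_{H^1}$, and $\Phi$ is strictly increasing with $\Phi(1)=0$. Hence, as long as $\cE$ is below a fixed small constant, \eqref{KM} holds with $K=2$, $M=1$. In that range $|T-1|^2\le C\cE$ and $N^2\le C\cD$. So \eqref{tameE} reads
\[
\sup_{[0,t]}\cE+\int_0^t\cD\le C\cE(0)\exp\Big(C\int_0^t\cD\Big).
\]
By \eqref{G2}, $\|T-1\|$ grows at most linearly in time. A continuity argument and Lemma \ref{local} complete the proof.
\end{proof}

\section{Proof of Theorem \ref{main}}

\subsection{Decay of the acoustic part and stability of the slow part}
We decompose the solution by setting
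\[
v=\mathbb P_Tw,\qquad a=w-v=T\nabla\phi,\qquad \sigma=\log T-\frac{\gamma-1}{\gamma}\e p .
\]
Under \eqref{KM}, $v$ and $a$ are bounded in $H^4$ by Lemma \ref{proj}. The entropy $\sigma$ satisfies
\begin{equation}\label{sig}
D_t\sigma=\dv g+\e f/\gamma .
\end{equation}

\begin{Proposition}\label{acoustic}
Assume \eqref{data1}--\eqref{data2}, and fix $K$, $M$ and $\tau<\infty$. Suppose that \eqref{KM} holds on $[0,\tau_\e]$, where $\tau_\e\le\tau$. Then
\[
\int_0^{\tau_\e}\|(p^\e,a^\e)\|_{W^{2,\infty}}\,{\rm d}t\to0\qquad\text{as }\e\to0 .
\]
\end{Proposition}

\begin{proof}
It suffices to prove the claim along a subsequence of any given sequence. Constants may now depend on $K,M,M_0$ and $\tau$.

\emph{Step 1. Compactness of the temperature.} Extend $T^\e$ to $[0,\tau]$ by its value at $\tau_\e$. By \eqref{G2}, $T^\e-1$ is bounded in $H^5$ and uniformly Lipschitz in time with values in $L^2$. Let $0\le\zeta\le1$ be smooth, with $\zeta=0$ for $|x|\le1$ and $\zeta=1$ for $|x|\ge2$. Put $\zeta_R=\zeta(\cdot/R)$. Observe that
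\[
g\cdot\nabla\sigma=kT^{-1}|\nabla T|^2-\tfrac{\gamma-1}\gamma\e\,g\cdot\nabla p\ge-\e|g||\nabla p| .
\]
Testing \eqref{sig} with $\zeta_R\sigma$, we obtain on $[0,\tau_\e]$
\[
\ddt\int\zeta_R\sigma^2\le C\int\zeta_R\sigma^2+C(R^{-1}+\e).
\]
By \eqref{data2}, it follows that
\[
\lim_{R\to\infty}\limsup_{\e\to0}\sup_{[0,\tau]}\|T^\e-1\|_{L^2(|x|>2R)}=0 .
\]
The theorems of Rellich and Arzel\`a--Ascoli give a subsequence along which $T^\e\to T_\infty$ in $C([0,\tau];1+L^2)$. By interpolation, the convergence also holds in $C([0,\tau];L^\infty)$. Each $T_\infty(t)$ is admissible in Proposition \ref{disp}.

\emph{Step 2. Freezing the coefficient.} Fix $J$. For $0\le t\le\tau_\e-J\e$, consider the function $r\mapsto(p^\e,w^\e)(t+\e r)$ on $[0,J]$. By \eqref{Z} and \eqref{G2}, it solves \eqref{ac} with $T_*=T_\infty(t)$ up to a source term. The $L^2$ norm of the source is at most
\[
C\e+C\|T^\e(t+\e r)-T_\infty(t)\|_{L^\infty},
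\]
which tends to zero uniformly in $t$ and $r$. Put $\Xi_\e=|(p^\e,\mathbb Qw^\e)|_*$. Duhamel's formula gives, uniformly in $t$,
\[
\frac1J\int_0^J\Xi_\e(t+\e r)\,{\rm d}r\le Cm_J(T_\infty(t))+o(1).
\]
We integrate in $t$. Since $\Xi_\e$ is bounded, the end intervals of length $J\e$ contribute $o(1)$. Therefore
\[
\limsup_{\e\to0}\int_0^{\tau_\e}\Xi_\e\,{\rm d}t\le C\int_0^\tau m_J(T_\infty(t))\,{\rm d}t .
\]
The right--hand side tends to zero as $J\to\infty$, by Proposition \ref{disp} and dominated convergence.

\emph{Step 3. Conclusion.} Splitting into low and high frequencies gives, for every $\eta>0$,
\begin{equation}\label{lowhigh}
\|X\|_{W^{2,\infty}}\le C_\eta|X|_*+\eta\|X\|_{H^4}.
\end{equation}
Hence $(p^\e,\mathbb Qw^\e)\to0$ in $L^1(0,\tau_\e;W^{2,\infty})$. The field $d=a-\mathbb Qw$ is divergence free, so it is orthogonal to $a/T$ and to $\mathbb Qw$. Thus
\[
\int\frac{|d|^2}T=\int\Big(1-\frac1T\Big)\mathbb Qw\cdot d\le C\|T-1\|\,\|\mathbb Qw\|_{L^\infty}\|d\| .
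\]
It follows that $\int_0^{\tau_\e}|a^\e|_*\,{\rm d}t\to0$. We conclude by \eqref{lowhigh}.
\end{proof}

Next, we derive equations for $(\sigma,v)$. We have $T^{-1}\partial_tw=T^{-1}\partial_tv+\nabla\partial_t\phi+T^{-2}(\partial_tT)a$. Divide the $w$--component of \eqref{Z} by $T$. In $(\cB Z)_w$, use the identities
\[
-\curl\curl w=\Delta v-\curl(T^{-1}\nabla T\times a),\qquad c(T)\nabla y=\nabla(c(T)y)-c'(T)y\nabla T,
\]
the second one with $y=\dv w=\dv a$ and with $y=\dv g$. All gradients, including $\e^{-1}\nabla p$, are collected in a single term $\nabla\Pi$. This gives
\[
T^{-1}\partial_tv-\mu\Delta v+\nabla\Pi=N_0+r_0 .
\]
Here $N_0$ is a sum of terms $c(T)V'_i\partial_jV'_l$, with $V'=(v,g)$. Apart from $\e G_w/T$, each term of $r_0$ is the product of $a$ or $\nabla a$ with a function bounded in $L^2$. In particular, testing with $\partial_tv$ shows that $\|\partial_tv\|\le C_M$.

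Let $\chi(\sigma)=e^\sigma k(e^\sigma)$. Up to errors $O(\e)$ in $H^3$, we may replace $T$ by $e^\sigma$ and $g$ by $\chi(\sigma)\nabla\sigma$. Together with \eqref{sig}, this yields
\begin{equation}\label{slow}
\left\{\begin{aligned}
&\partial_t\sigma-\chi\Delta\sigma=-v\cdot\nabla\sigma+(\chi'-\chi)|\nabla\sigma|^2+r_1,\\
&e^{-\sigma}\partial_tv-\mu(e^\sigma)\Delta v+\nabla\Pi=N_1(\sigma,W,\nabla W)+r_2,\qquad\dv v=0 .
\end{aligned}\right.
\end{equation}
Here $W=(v,\nabla\sigma)$, and $N_1$ is a smooth function, independent of $\e$, with $|N_1|\le C(|W||\nabla W|+|W|^3)$ for bounded $\sigma$. The remainder $r=(r_1,r_2)$ satisfies
\begin{equation}\label{res}
\|r\|\le C_M\big(\e+\|a\|_{W^{1,\infty}}\big).
\end{equation}

The same calculation applies to \eqref{LIM}, with $p=f=0$, $a=0$, $G=0$, and with $\nabla\pi$ in place of $\e^{-1}\nabla p$. It shows that \eqref{LIM} is equivalent to \eqref{slow} with $r=0$ and $\sigma=\log\bar T$.

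\begin{Lemma}\label{stab}
Let $(\sigma_i,v_i)$, $i=1,2$, solve \eqref{slow} on $[0,\tau]$ with remainders $r^{(i)}$. Assume that $\|(\sigma_i,v_i)\|_{H^4}+\|\partial_t\sigma_i\|_{H^2}+\|\partial_tv_i\|\le B$. Then the differences $\tilde\sigma,\tilde v,\tilde r$ satisfy
\[
\sup_{[0,\tau]}\big(\|\tilde\sigma\|_{H^1}^2+\|\tilde v\|^2\big)\le Ce^{C\tau}\Big(\|\tilde\sigma(0)\|_{H^1}^2+\|\tilde v(0)\|^2+\int_0^\tau\|\tilde r\|^2\Big),\qquad C=C(B).
\]
\end{Lemma}

\begin{proof}
Subtracting the equations gives
\[
\partial_t\tilde\sigma-\chi(\sigma_1)\Delta\tilde\sigma=f_1,\qquad
e^{-\sigma_1}\partial_t\tilde v-\mu(e^{\sigma_1})\Delta\tilde v+\nabla\tilde\Pi=f_2,
\]
where
\[
\|f_1\|\le C\big(\|\tilde\sigma\|_{H^1}+\|\tilde v\|+\|\tilde r\|\big),\qquad
\|f_2\|\le C\big(\|\tilde\sigma\|_{H^2}+\|\tilde v\|_{H^1}+\|\tilde r\|\big).
\]
For the term $(e^{-\sigma_1}-e^{-\sigma_2})\partial_tv_2$ we used $H^2\subset L^\infty$. Test the first equation with $\tilde\sigma-\Delta\tilde\sigma$ and the second with $\tilde v$. The resulting dissipation $c(\|\Delta\tilde\sigma\|^2+\|\nabla\tilde v\|^2)$ absorbs the highest--order terms by Young's inequality. Gronwall's inequality finishes the proof.
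\end{proof}

In the setting of Proposition \ref{acoustic}, the pairs $(\sigma^\e,v^\e)$ satisfy the bounds of Lemma \ref{stab} uniformly in $\e$. By \eqref{res}, their remainders tend to zero in $L^2(0,\tau_\e;L^2)$. By \eqref{data1}--\eqref{data2}, their initial values tend to $(\log\bar T_0,\bar v_0)$ in $H^1\times L^2$.

\subsection{The limit system}
Local well--posedness of \eqref{LIM} is known in various spaces \cite{Alazard,DL}. We include the version that we need.

\begin{Proposition}\label{limloc}
{\rm(i)} Assume \eqref{data1}--\eqref{data2}. Suppose that, along a sequence $\e\to0$, the solutions satisfy \eqref{KM} on a fixed interval $[0,\tau]$, with $\int_0^\tau\cD$ bounded. Then \eqref{LIM} has a solution on $[0,\tau]$ with data $(\bar v_0,\bar T_0)$.

{\rm(ii)} For $\bar v_0\in H^4$ divergence free and $0<\bar T_0\in1+H^5$, system \eqref{LIM} has a unique maximal solution. It satisfies $\inf\bar T_0\le\bar T\le\sup\bar T_0$. If $\tau^*<\infty$, then $\|\bar V(t)\|_{H^4}\to\infty$ as $t\to\tau^*$.
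\end{Proposition}

\begin{proof}
(i) By Lemma \ref{stab}, $(\sigma^\e,v^\e)$ is a Cauchy sequence in $C([0,\tau];H^1\times L^2)$. By interpolation it also converges in $C([0,\tau];H^3)$. The limit solves \eqref{slow} with $r=0$. Since $a^\e\to0$, the field $\bar V$ is the weak limit of $V^\e$, and so $\bar V\in L^\infty_tH^4\cap L^2_tH^5$. The equations and Lemma \ref{proj} give $\partial_t\bar V\in L^2_tH^3$. Hence $\bar V\in C_tH^4$.

(ii) Uniqueness follows from Lemma \ref{stab}, and the bounds on $\bar T$ from the maximum principle for \eqref{slow}. For existence, solve \eqref{NEW} with the data $p_0=0$, $w_0=\bar v_0$, $T_0=\bar T_0$. Choose $K$ such that $\bar T_0$ satisfies the first two conditions of \eqref{KM} with $K/2$, and let $M^2=2A_K\cE(0)+1$. While \eqref{KM} holds, we have $N\le C_M$. By \eqref{G2} and interpolation, we also have $\|T(t)-T(0)\|_{H^4}\le C_M(t+t^{1/2})$. So Proposition \ref{tame} propagates \eqref{KM}, for small $\e$, up to a time that depends only on $K$ and $\cE(0)$. Part (i) gives a solution of \eqref{LIM} up to that time. The blow--up criterion follows.
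\end{proof}

\begin{Proposition}\label{limglob}
If $\tau^*=\infty$, then
\begin{equation}\label{limD}
\sup_{t\ge0}\|\bar V(t)\|_{H^4}^2+\int_0^\infty\|\nabla\bar V\|_{H^4}^2\,{\rm d}t<\infty .
\end{equation}
Moreover, $\tau^*=\infty$ in case {\rm(c)} of Corollary \ref{cor}.
\end{Proposition}

\begin{proof}
We drop the bars and put $\rho=1/T$, $\sigma=\log T$, $W=(v,\nabla\sigma)$.

\emph{Step 1. Decay of the temperature.} We have $\partial_t\rho+\dv(\rho u)=0$, which can be written as
\begin{equation}\label{rho}
\partial_t\rho+v\cdot\nabla\rho=\dv(\chi\nabla\rho).
\end{equation}
The coefficient $\chi$ lies between two positive constants, by the maximum principle. Lemma \ref{nash} gives $\|\rho-1\|_{L^\infty}\le Ct^{-3/4}$. So, for a small $\eta>0$ to be fixed below, there is $t_0$ such that $|\sigma|\le\eta$ for $t\ge t_0$. From now on $t\ge t_0$, and constants depend only on $\gamma,\mu,\lambda,\kappa$.

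\emph{Step 2. The $L^2$ estimate.} We use
\[
\|\nabla\sigma\|_{L^4}^2\le C\|\sigma\|_{L^\infty}\|\nabla^2\sigma\|\le C\eta\|\nabla^2\sigma\| .
\]
In particular, $\|\nabla u\|\le C\|\nabla W\|$. Write $\rho g=\nabla\Psi$, where $\Psi=\int_1^Tk(s)s^{-1}{\rm d}s=O(\eta)$. Then
\[
\rho D_tg=\nabla\partial_t\Psi+\sum_j\partial_j(u_j\nabla\Psi).
\]
Testing the momentum equation with $v$, and using $\dv v=0$, we get
\[
\frac12\ddt\int\rho|v|^2+\int\mathbb S:\nabla v=\sum_{i,j}\int u_j\,\partial_i\Psi\,\partial_jv_i=-\sum_{i,j}\int\Psi\,\partial_iu_j\,\partial_jv_i .
\]
The right--hand side is $O(\eta\|\nabla W\|^2)$. Since $g$ is a gradient, $\int\mathbb S:\nabla v=\mu(1)\|\nabla v\|^2+O(\eta\|\nabla W\|^2)$. Testing the first equation of \eqref{slow} with $-\Delta\sigma$ gives
\[
\frac12\ddt\|\nabla\sigma\|^2+\int\chi|\Delta\sigma|^2\le C\|\nabla\sigma\|_{L^4}^2\big(\|\nabla v\|+\|\Delta\sigma\|\big)\le C\eta\|\nabla W\|^2 .
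\]
Thus, for small $\eta$,
\begin{equation}\label{lim0}
\ddt\int\big(\rho|v|^2+|\nabla\sigma|^2\big)+c\|\nabla W\|^2\le0 .
\end{equation}

\emph{Step 3. The $H^1$ estimate.} Suppose that $\|W\|_{L^3}\le\eta$. By \eqref{GN} with $J=2$, the function $|W||\nabla W|+|W|^3$ is bounded in $L^2$ by $C\eta\|\nabla^2W\|$. Write the second equation of \eqref{slow} as
\[
\partial_tv-\mu(1)\Delta v+\nabla\Pi=(1-e^{-\sigma})\partial_tv+(\mu-\mu(1))\Delta v+N_1 .
\]
Apply the Leray projection and take the square of the $L^2$ norm. This gives
\[
\mu(1)\ddt\|\nabla v\|^2+\|\partial_tv\|^2+\mu(1)^2\|\Delta v\|^2\le C\eta^2\big(\|\partial_tv\|^2+\|\nabla^2W\|^2\big).
\]
Also, $|\partial_t\nabla\sigma-\chi\Delta\nabla\sigma|\le C(|W||\nabla W|+|W|^3)$, and we test this equation with $-\Delta\nabla\sigma$. For small $\eta$, the two estimates yield
\begin{equation}\label{lim1}
\ddt\big(\mu(1)\|\nabla v\|^2+\|\nabla^2\sigma\|^2\big)\le0 .
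\end{equation}
By \eqref{lim0}, there is $t_1\ge t_0$ at which $\|W\|\|\nabla W\|$ is as small as we wish. Recall that $\|W\|_{L^3}^2\le C\|W\|\|\nabla W\|$. Then \eqref{lim0}, \eqref{lim1} and a continuity argument give $\|W\|_{L^3}\le\eta$ for all $t\ge t_1$.

\emph{Step 4. The $H^4$ estimate.} The function $Z=(0,V)$ satisfies \eqref{Z} with $G=0$, and with $\e^{-1}\cA Z$ replaced by $(0,T\nabla\pi,0)$. The operator $\cM$ preserves fields of this last form, and it preserves the condition $\dv X_w=0$. So $Y=\cM^2Z$ satisfies \eqref{Y} with $G'=0$, and with a pressure term that is orthogonal to $\Sigma Y$. Hence \eqref{basicE} holds for $X=Y$, $\mathcal R=F'$ and $f=0$.

Insert $Y=T^2\Delta^2Z+\cP_5$ and $\nabla Y=T^2\nabla\Delta^2Z+\cP_6$. We obtain $\ddt\cH(Y)+c\|\nabla^5V\|^2$ on the left. On the right we obtain a sum of integrals
\[
C\int\prod_{j=1}^n|\nabla^{l_j}V|,\qquad n\ge3,\quad l_j\le5,\quad\sum_{j=1}^n(l_j+1)=12 .
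\]
By H\"older's inequality and \eqref{GN} with $J=5$, each of them is at most $C\|V\|_{L^3}^{n-2}\|\nabla^5V\|^2\le C\eta\|\nabla^5V\|^2$. Likewise, \eqref{GN} with $J=4$ gives $\|\cP_5\|\le C\eta\|\nabla^4V\|$. Therefore, for small $\eta$ and $t\ge t_1$, $\cH(Y)$ is equivalent to $\|\nabla^4V\|^2$, and
\[
\ddt\cH(Y)+c\|\nabla^5V\|^2\le0 .
\]
Together with \eqref{lim0} and the regularity on $[0,t_1]$, this proves \eqref{limD}.

In case (c), $\|\sigma(0)\|_{L^\infty}^2\le C\|W_0\|\|\nabla W_0\|$ is small. By the maximum principle, Steps 2--4 then apply on $[0,\tau^*)$ with $t_0=t_1=0$. They bound $\|V\|_{H^4}$, and so $\tau^*=\infty$.
\end{proof}

\subsection{Proof of the lifespan statement}
Let $\tau<\tau^*$, and let $\bar N$ be the quantity $N$ for $\bar Z=(0,\bar V)$. Choose $K$ and $\Lambda$ such that
\begin{equation}\label{choice}
2K^{-1}\le\bar T\le K/2\quad\text{and}\quad\|\nabla\bar T\|_{H^3}\le K/2\quad\text{on }[0,\tau],\qquad\int_0^\tau\bar N^2\le\Lambda .
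\end{equation}
Let $E_0>0$ be a bound for $\cE(0)$ that is uniform in $\e$, and define
\begin{equation}\label{Mdef}
M^2=2A_KE_0\,e^{A_K(\Lambda+1)} .
\end{equation}
By \eqref{data1}--\eqref{data2}, $T_0^\e-\bar T_0\to0$ in $H^4$. So, for small $\e$, \eqref{KM} holds strictly at $t=0$. Let $\tau_\e$ be the largest time in $(0,\tau]$ such that the solution exists and satisfies \eqref{KM} on $[0,\tau_\e]$. By Lemma \ref{local}, this time is well defined and the solution extends beyond it.

We apply Proposition \ref{acoustic}, and then Lemma \ref{stab} to $(\sigma^\e,v^\e)$ and $(\log\bar T,\bar v)$. After interpolation with the uniform bounds, we obtain, for $s<4$,
\begin{equation}\label{close}
\sup_{[0,\tau_\e]}\big(\|T^\e-\bar T\|_{H^{s+1}}+\|v^\e-\bar v\|_{H^s}\big)+\int_0^{\tau_\e}\|Z^\e-\bar Z\|_{W^{2,\infty}}\,{\rm d}t\to0 .
\end{equation}
Thus, for small $\e$, the first two conditions of \eqref{KM} hold strictly on $[0,\tau_\e]$. Since $Z^\e$ is bounded in $W^{2,\infty}$, \eqref{close} also gives $\int_0^{\tau_\e}N^2\le\Lambda+1$ for small $\e$. Proposition \ref{tame} now shows that
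\begin{equation}\label{Mbound}
\sup_{[0,\tau_\e]}\cE+\int_0^{\tau_\e}\cD\le M^2/2 .
\end{equation}
So all the conditions in \eqref{KM} are strict at time $\tau_\e$, and therefore $\tau_\e=\tau$. The convergence \eqref{conv1} follows from \eqref{close}.

\subsection{Proof of global existence and of the converse}
The next lemma passes from a long finite interval to the half--line. The constants $\delta_0,\e_2$ are those of Lemma \ref{small}.

\begin{Lemma}\label{tail}
For $M\ge1$ and $0<\delta\le\delta_0$, there is $\tau=\tau(M,\delta)$ with the following property. Suppose that $\e\le\e_2$, and that a solution of \eqref{NEW} satisfies $\sup_{[0,\tau]}\cE+\int_0^\tau\cD\le M^2$. Then the solution is global, $1/2\le T\le2$ for $t\ge\tau$, and
\begin{gather}
\sup_{t\ge\tau}\cE+\int_\tau^\infty\cD\le C(M,\delta),\label{tail1}\\
\sup_{t\ge\tau}\big(\|T-1\|_{W^{3,\infty}}+\|(Z,v)\|_{W^{2,\infty}}\big)+\|Z\|_{L^2(\tau,\infty;W^{2,\infty})}\le C\delta,\label{tail2}
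\end{gather}
where the last constant $C$ does not depend on $M$, $\delta$ or $\e$.
\end{Lemma}

\begin{proof}
There is $t_*\in[0,\tau]$ with $\|\nabla Z(t_*)\|_{H^3}^2\le M^2/\tau$. For $R\ge1$, put
\[
(p_R,u_R)(t,x)=R\,(p,u)(t_*+R^2t,Rx),\qquad T_R(t,x)=T(t_*+R^2t,Rx).
\]
This is a solution of \eqref{NEW} with Mach number $\e/R$ and the same functions $\mu,\lambda,\kappa$. The functions $Z$ and $v$ transform in the same way as $u$. In particular, $\|\nabla^jZ_R(0)\|=R^{j-1/2}\|\nabla^jZ(t_*)\|$, so that
\[
\|Z_R(0)\|_{H^4}\le CM\big(R^{-1/2}+R^{7/2}\tau^{-1/2}\big).
\]
Choose first $R$ and then $\tau$ so that the right--hand side is at most $\delta$. Lemma \ref{small} applies to the rescaled solution, and scaling back gives \eqref{tail1}.

By Lemma \ref{proj} and Sobolev's inequality, \eqref{tail2} holds for the rescaled solution on $[0,\infty)$. None of the norms in \eqref{tail2} increases when we scale back, because $R\ge1$.
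\end{proof}

Assume that $\tau^*=\infty$. By Proposition \ref{limglob}, $\bar N$ belongs to $L^2(0,\infty)$, and $K,\Lambda$ in \eqref{choice} can be chosen independently of $\tau$. Hence \emph{the constant $M$ in \eqref{Mdef} does not depend on $\tau$}; only the required smallness of $\e$ does. We may assume that $M\ge1$, and we take $\tau=\tau(M,\delta_0)$. For $\e\le\e_0$, with $\e_0\le\e_2$ small, \eqref{Mbound} holds on $[0,\tau]$. Lemma \ref{tail} then gives global existence and \eqref{unif}.

Now apply Lemma \ref{tail} again, with the constant from \eqref{unif} and an arbitrary $\delta\le\delta_0$. We find a time $\tau_\delta$ after which \eqref{tail2} holds for all $\e\le\e_0$. This proves the uniform decay as $t\to\infty$. By \eqref{conv1}, the limit solution also satisfies \eqref{tail2} after $\tau_\delta$. Using \eqref{conv1} on $[0,\tau_\delta]$, we see that the upper limit of the left--hand side of \eqref{conv2} is at most $C\delta$. Since $\delta$ is arbitrary, \eqref{conv2} follows.

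Conversely, suppose that \eqref{unif} holds along a sequence $\e\to0$. Proposition \ref{limloc}(i) provides a solution of \eqref{LIM} on every bounded interval. By uniqueness, $\tau^*=\infty$. The proof of Theorem \ref{main} is complete. \qed

\subsection{Proof of Corollary \ref{cor}}
If the first assertion failed for some $M_0$, there would be a sequence $\e\to0$ and data satisfying \eqref{data1}--\eqref{data2} whose solutions are not global. This contradicts Theorem \ref{main}.

Case (b) is immediate, since $\bar T\equiv1$. Case (c) is contained in Proposition \ref{limglob}.

In case (a), uniqueness and the invariance of \eqref{LIM} under $O(3)$ show that $\bar v$ is a radial vector field. Since it is continuous and divergence free, it vanishes. Then \eqref{rho} becomes a scalar uniformly parabolic equation $\partial_t\rho=\dv(\chi\nabla\rho)$, where $\chi$ is a smooth function of the bounded solution $\rho$. Suppose that $\tau^*<\infty$. By Lemma \ref{nash}, $\nabla\rho$ is bounded on $[\tau^*/2,\tau^*)$. The standard commutator estimate gives
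\[
\ddt\|\rho-1\|_{H^5}^2\le C\|\nabla\rho\|_{L^\infty}^2\|\rho-1\|_{H^5}^2 .
\]
So $\|\bar V\|_{H^4}$ stays bounded, in contradiction with Proposition \ref{limloc}(ii). \qed

\appendix
\section{Analytic tools}

\begin{Lemma}\label{local}
Fix $\e>0$. For $(p_0,u_0)\in H^4$ and $0<T_0\in1+H^5$, system \eqref{NEW} has a unique maximal solution in the class \eqref{class}. It can be continued as long as $\|(p,u,T-1)\|_{H^4}+\|1/T\|_{L^\infty}$ stays bounded.
\end{Lemma}

\begin{proof}
With $T-1\in C_tH^4\cap L^2_tH^5$, this is the classical local theory for symmetrizable hyperbolic--parabolic systems; see \cite{Kawashima,MN}. The temperature then solves a linear parabolic equation with leading term $\gamma kTe^{-\e p}\Delta T$ and right--hand side in $L^2_tH^4$. Parabolic regularity gives the additional derivative.
\end{proof}

The following Sobolev, Moser and Gagliardo--Nirenberg inequalities are standard; see \cite{Majda,Nirenberg}.

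\begin{Lemma}\label{calculus}
For functions in $H^m(\R^3)$ with $m$ large enough, we have $\|y\|_{L^\infty}\le C\|\nabla y\|_{H^1}$ and
\[
\|yz\|_{H^j}\le C\big(\|y\|_{L^\infty}\|z\|_{H^j}+\|z\|_{L^\infty}\|\nabla^jy\|\big).
\]
For smooth $c$ and $j\ge1$, we have $\|\nabla^jc(y)\|\le C(\|y\|_{L^\infty})\|\nabla^jy\|$. Moreover, for $J\ge1$ and $0\le j\le J$,
\begin{equation}\label{GN}
\|\nabla^jy\|_{L^{2(J+1)/(j+1)}}\le C\|y\|_{L^3}^{1-\frac{j+1}{J+1}}\|\nabla^Jy\|^{\frac{j+1}{J+1}} .
\end{equation}
\end{Lemma}

\begin{Lemma}\label{proj}
If $K^{-1}\le T\le K$ and $\|\nabla T\|_{H^3}\le K$, then $\|\mathbb P_Tw\|_{H^j}\le C_K\|w\|_{H^j}$ for $0\le j\le4$.
\end{Lemma}

\begin{proof}
We have $\mathbb P_Tw=w-T\nabla\phi$, where $\dv(T\nabla\phi)=\dv w$ and $\|\nabla\phi\|\le K\|w\|$. The identity $\Delta\phi=T^{-1}(\dv w-\nabla T\cdot\nabla\phi)$ gives
\[
\|\nabla\phi\|_{H^{j+1}}\le C_K\big(\|w\|_{H^{j+1}}+\|\nabla\phi\|_{H^j}\big),\qquad j\le3 .
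\]
The claim follows by induction.
\end{proof}

\begin{Lemma}\label{spec}
{\rm(i) (Koch--Tataru \cite{KT})} If $\mathcal V\in L^{(n+1)/2}(\R^n)$, $n\ge2$, then $-\Delta-\mathcal V$ has no positive eigenvalue.

{\rm(ii) (RAGE; see \cite[Section 5.4]{CFKS})} If $A$ is self--adjoint without eigenvalues and $\mathcal C$ is compact, then
\[
\sup_{\|\varphi\|\le1}\frac1J\int_0^J\|\mathcal Ce^{irA}\varphi\|^2\,{\rm d}r\to0\qquad\text{as }J\to\infty .
\]

{\rm(iii) (Strichartz \cite{Strichartz})} $\|e^{\pm ir\sqrt{-\Delta}}\varphi\|_{L^4(\R\times\R^3)}\le C\|\varphi\|_{\dot H^{1/2}}$.
\end{Lemma}

\begin{Lemma}\label{nash}
Let $y\in C_tH^5$ solve $\partial_ty+v\cdot\nabla y=\dv(\chi\nabla y)$ in $\R^3$. Assume that $v$ is bounded on compact time intervals, $\dv v=0$, and $0<\chi_0\le\chi\le\chi_1$. Then
\[
\|y(t)\|_{L^\infty}\le C(\chi_0)\,t^{-3/4}\|y(0)\| .
\]
If $v=0$ and $\chi$ is a smooth function of $y$, then $\|\nabla y(t)\|_{L^\infty}$ is bounded for $t\ge t_0>0$ in terms of $t_0$, $\chi$ and $\sup|y|$.
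\end{Lemma}

\begin{proof}
The first bound is due to Nash \cite{Nash}. Its proof by iteration uses only the $L^q$ energy identities, from which a divergence--free drift drops out. The second is the interior gradient estimate for quasilinear equations in divergence form \cite[Chapter V]{LSU}.
\end{proof}

\begin{thebibliography}{99}
\bibitem{Alazard} T. Alazard, Low Mach number limit of the full Navier--Stokes equations, Arch. Ration. Mech. Anal. 180 (2006), 1--73.
\bibitem{BGZ} D. Bresch, V. Giovangigli, E. Zatorska, Two-velocity hydrodynamics in fluid mechanics: Part I. Well posedness for zero Mach number systems, J. Math. Pures Appl. 104 (2015), 762--800.
\bibitem{CFKS} H. L. Cycon, R. G. Froese, W. Kirsch, B. Simon, Schr\"odinger Operators, Springer, 1987.
\bibitem{Danchin} R. Danchin, Zero Mach number limit in critical spaces for compressible Navier--Stokes equations, Ann. Sci. \'Ecole Norm. Sup. 35 (2002), 27--75.
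\bibitem{DL} R. Danchin, X. Liao, On the well-posedness of the full low Mach number limit system in general critical Besov spaces, Commun. Contemp. Math. 14 (2012), 1250022.
\bibitem{DG} B. Desjardins, E. Grenier, Low Mach number limit of viscous compressible flows in the whole space, Proc. R. Soc. Lond. A 455 (1999), 2271--2279.
\bibitem{Feireisl} E. Feireisl, Incompressible limits and propagation of acoustic waves in large domains with boundaries, Comm. Math. Phys. 294 (2010), 73--95.
\bibitem{Fujii} M. Fujii, Low Mach number limit of the global solution to the compressible Navier--Stokes system for large data in the critical Besov space, Math. Ann. (2024); arXiv:2210.08743.
\bibitem{GIP} I. Gallagher, D. Iftimie, F. Planchon, Asymptotics and stability for global solutions to the Navier--Stokes equations, Ann. Inst. Fourier 53 (2003), 1387--1424.
\bibitem{GJJO} X. Gu, S. Jiang, Q. Ju, Y. Ou, Low Mach number limit of the full Navier--Stokes equations with no-slip boundary conditions and large temperature variations, arXiv:2610.06567.
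\bibitem{HWW} F. Huang, T.-Y. Wang, Y. Wang, Diffusive wave in the low Mach limit for compressible Navier--Stokes equations, Adv. Math. 319 (2017), 348--395.
\bibitem{JLM} Q. Ju, R. Li, F. Meng, Low Mach number limit around the planar diffusion wave for 3D Navier--Stokes--Fourier equations, arXiv:2609.27281.
\bibitem{Kawashima} S. Kawashima, Systems of a hyperbolic-parabolic composite type, with applications to the equations of magnetohydrodynamics, Thesis, Kyoto University, 1983.
\bibitem{KM} S. Klainerman, A. Majda, Singular limits of quasilinear hyperbolic systems with large parameters and the incompressible limit of compressible fluids, Comm. Pure Appl. Math. 34 (1981), 481--524.
\bibitem{KT} H. Koch, D. Tataru, Carleman estimates and absence of embedded eigenvalues, Comm. Math. Phys. 267 (2006), 419--449.
\bibitem{LSU} O. A. Ladyzhenskaya, V. A. Solonnikov, N. N. Ural'tseva, Linear and Quasi-linear Equations of Parabolic Type, Amer. Math. Soc., 1968.
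\bibitem{LWWZ} Y. Li, H. Wang, G. Wu, Y. Zhang, Global existence and decay rates for a generic compressible two-fluid model, arXiv:2108.06974.
\bibitem{Liao} X. Liao, A global existence result for a zero Mach number system, J. Math. Fluid Mech. 16 (2014), 77--103.
\bibitem{Lions} P.-L. Lions, Mathematical Topics in Fluid Mechanics, Vol. 1, Oxford University Press, 1996.
\bibitem{Majda} A. Majda, Compressible Fluid Flow and Systems of Conservation Laws in Several Space Variables, Springer, 1984.
\bibitem{MN} A. Matsumura, T. Nishida, The initial value problem for the equations of motion of viscous and heat-conductive gases, J. Math. Kyoto Univ. 20 (1980), 67--104.
\bibitem{MS} G. M\'etivier, S. Schochet, The incompressible limit of the non-isentropic Euler equations, Arch. Ration. Mech. Anal. 158 (2001), 61--90.
\bibitem{Nash} J. Nash, Continuity of solutions of parabolic and elliptic equations, Amer. J. Math. 80 (1958), 931--954.
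\bibitem{Nirenberg} L. Nirenberg, On elliptic partial differential equations, Ann. Scuola Norm. Sup. Pisa 13 (1959), 115--162.
\bibitem{Strichartz} R. S. Strichartz, Restrictions of Fourier transforms to quadratic surfaces and decay of solutions of wave equations, Duke Math. J. 44 (1977), 705--714.
\end{thebibliography}

\end{document}
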